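\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\roman*),font=\normalfont}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\F{\mathbb F}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\St{\mathrm{St}}
\def\CE{\mathrm{CE}}
\def\G{\mathcal G}
\def\I{\mathcal I}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{The Bass--Tate lemma for the homology of general linear groups}
\author{Claude}
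\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a quadratic extension of an infinite field $F$, or a quaternion division algebra containing $F$ as a maximal subfield.
We show that the chains on the groups $\GL_n(L)$, as a module over the chains on the groups $\GL_n(F)$, have derived indecomposables only in degrees $\geq 2n-1$ in rank $n$.
This range is sharp, and the part of the statement that concerns Milnor K-theory is a lemma of Bass and Tate.
We deduce Milnor's isomorphism conjecture for $\GL_n(\HH)$ in degrees $\leq 5n/3$.
For a quadratic extension of fields, we deduce that the Goncharov Lie coalgebra of $L$ is cofree modulo that of $F$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $L/F$ be a quadratic extension of fields. Bass and Tate proved that $K^M_*(L)$ is generated as a $K^M_*(F)$-module in degrees $\leq 1$ \cite[I.5]{BT}.
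For infinite fields, $K_n^M$ is the first nonzero relative homology group of the pair $(\GL_n,\GL_{n-1})$ \cite{NS}.
In this article, we extend the lemma of Bass and Tate to the homology of $\GL_n$ in all degrees up to $2n-2$.

We allow $L$ to be noncommutative. A \emph{quadratic pair} $F\subset L$ consists of an infinite field $k$, a finite field extension $F$ of $k$, and a division $k$-algebra $L$ containing $F$ with $\dim_kL=2\dim_kF$.
The examples are the quadratic extensions of infinite fields, separable or not, and the maximal subfields of quaternion division algebras, such as $\C\subset\HH$.

For a division ring $D$, block sum makes
\[
A_D=\bigoplus_{n\geq 0}C_*(\GL_n(D);\Z)
\]
into a differential graded algebra with a second grading, the \emph{rank} $n$. It is augmented by the projection onto rank $0$.
For a quadratic pair, we consider the derived indecomposables
\[
B=\Z\otimes^{\mathrm L}_{A_F}A_L=\bigoplus_{n\geq 0}B_n
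\]
of the $A_F$-module $A_L$. The homology of $B_n$ records the generators, relations and higher syzygies of this module in rank $n$.

\begin{theorem}[The relative vanishing line, {Theorem~\ref{thm:main}}]
\label{intro:main}
For every quadratic pair $F\subset L$ and every $n\geq 1$, there is a $\GL_n(L)$-module $\St_n(L/F)$ and an isomorphism
\[
H_d(B_n)\simeq H_{d-2n+1}(\GL_n(L);\St_n(L/F)).
\]
In particular, $H_d(B_n)=0$ for $d<2n-1$.
\end{theorem}

The range is optimal for every $n$ (Remark~\ref{rmk:sharp}). The analogous statement for quartic extensions is false (Remark~\ref{rmk:BT}).
The closest earlier result is the theorem of Galatius, Kupers and Randal-Williams that the $E_\infty$-homology of $A_F$ vanishes in degrees $d<2n-2$ \cite[Theorem A]{GKRW}.
That theorem concerns generators of $A_L$ as an algebra. Theorem~\ref{intro:main} says that, in about the same range, no products of two classes coming from $L$ are needed as generators.

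Our first application is to Milnor's isomorphism conjecture \cite{Milnor}, which asserts that $BG^\delta\to BG$ is an isomorphism on homology with finite coefficients for every Lie group $G$.
For $G=\GL_n(\HH)$, it is known in degrees $\leq n$, by the stable theorem of Suslin \cite{Suslin} and the stability theorem of Sah \cite{Sah}. We know of no better slope in the literature.

\begin{theorem}[Milnor's conjecture for the quaternions, {Theorem~\ref{thm:quaternions}}]
\label{intro:quaternions}
Let $\ell$ be a prime.
\begin{enumerate}
	\item $H_d(\GL_n(\HH),\GL_{n-1}(\HH);\F_\ell)=0$ for $d<(5n-1)/3$.
	\item The map $H_d(B\GL_n(\HH)^\delta;\F_\ell)\to H_d(B\GL_n(\HH);\F_\ell)$ is an isomorphism for $d\leq 5n/3$, and likewise for $\SL_n(\HH)$.
\end{enumerate}
\end{theorem}

Our second application is to the Goncharov Lie coalgebra $\G(F)$ of a field, introduced by Kupers, Rudenko and Sierra \cite{KRS1}.
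It is spanned by multiple polylogarithms with arguments in $F$. It is conjectured to be the Lie coalgebra of mixed Tate motives over $F$, and this is a theorem for number fields \cite{KRS2}.

\begin{theorem}[Relative freeness, {Theorem~\ref{thm:cofree}}]
\label{intro:cofree}
For every quadratic extension $L/F$ of infinite fields, the cokernel of $\G(F)\to\G(L)$ is a cofree Lie coalgebra.
Its space of cogenerators in weight $n$ is a quotient of the coinvariants of $\GL_n(L)$ on $\St_n(L/F)\otimes\Q$.
\end{theorem}

Dually, the kernel of the map of polylogarithmic Galois groups induced by $F\subset L$ is a free prounipotent group.

These results fall short of the two conjectures behind them. We prove Milnor's conjecture for $\GL_n(\HH)$ only in the stated range.
We also do not prove Galois descent for the cohomology of $\G$, which is predicted by \cite[Conjecture A.b]{KRS1}.
For quadratic extensions, Corollary~\ref{cor:descent} reduces one half of it to a statement about the coinvariants of $\St_n(L/F)$.

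\subsection*{Conventions}

Vector spaces over $L$ and $F$ are right vector spaces, and matrices act on the left. Groups are discrete unless they are called Lie groups. Chains are normalized.
A subset of a finite-dimensional $k$-vector space is \emph{open} if it is Zariski open. As $k$ is infinite, a finite intersection of nonempty open subsets is nonempty.
We put $\GL_{-1}=\varnothing$ in relative homology groups.

\section{The generic part of a building}

Let $k\subset F$ be as above and let $E$ be an $F$-vector space of dimension $m\geq 2$.
The Tits building $T(E)$ is the simplicial complex of flags of proper nonzero subspaces of $E$. It has dimension $m-2$, and its chambers are the complete flags.
An ordered basis $f_1,\dots,f_m$ \emph{spans} the chamber with members $f_1F+\dots+f_iF$. The chambers spanned by all its reorderings form an apartment, which is an $(m-2)$-sphere.
We use the standard properties of spherical buildings as in \cite{AB}.

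\begin{definition}
A set $\Omega$ of chambers is \emph{open} if the bases that span a chamber in $\Omega$ form an open subset of the $k$-vector space $E^m$.
We denote by $T_\Omega\subset T(E)$ the subcomplex formed by the chambers in $\Omega$ and their faces.
\end{definition}

\begin{lemma}\label{lem:generic-apartment}
Let $\Omega$ be open and let $d\in\Omega$. Consider the chambers $c$ opposite to $d$ such that the apartment containing $c$ and $d$ lies in $T_\Omega$. They form a nonempty open set.
\end{lemma}

\begin{proof}
Choose a basis spanning $d$ and let $U\subset\GL_m(F)$ be the upper unitriangular group, which is an affine space over $k$.
The chambers opposite to $d$ are the $uw_0d$, where $w_0$ is the longest permutation and $u\in U$ is unique. The apartment containing $d$ and $uw_0d$ consists of the chambers $uwd$ for $w\in\Sigma_m$.
The chambers opposite to $d$ form an open set, and by Gaussian elimination $u$ is a regular function over $k$ of a basis spanning $uw_0d$.
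It therefore suffices to show that each of the open subsets
\[
U_w=\{u\in U\mid uwd\in\Omega\}\subset U
\]
is nonempty.

Let $d'\in\Omega$ be spanned by $f_1,\dots,f_m$. Replacing $f_i$ by $f_i+f_{i+1}t$ with $t\in k^\times$ gives a chamber that differs from $d'$ exactly in its $i$th member. This chamber lies in $\Omega$ for all but finitely many $t$.
Starting from $d$ and following a reduced word for $w$, we thus find a gallery of reduced type $w$ inside $\Omega$.
Its last chamber is at Weyl distance $w$ from $d$, so it is of the form $uwd$.
\end{proof}

\begin{proposition}\label{prop:spherical}
Let $\Omega$ be open and nonempty. Then $\tilde H_i(T_\Omega;\Z)=0$ for $i\neq m-2$, and $\tilde H_{m-2}(T_\Omega;\Z)$ is generated by the classes of the apartments contained in $T_\Omega$.
\end{proposition}

\begin{proof}
A given cycle is supported on finitely many closed chambers $d_1,\dots,d_r\in\Omega$.
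By Lemma~\ref{lem:generic-apartment}, there is a chamber $c$ opposite to every $d_j$ such that the apartment $X_j$ containing $c$ and $d_j$ lies in $T_\Omega$.
It suffices to prove both assertions for $X_1\cup\dots\cup X_r$.

The intersection of any nonempty subfamily of the $X_j$ is a convex subcomplex of an apartment that contains the chamber $c$. It is therefore either the whole apartment or contractible. In both cases its reduced homology vanishes in degrees $<m-2$.
By the Mayer--Vietoris sequence and induction on the number of terms, the same holds for any union of such intersections.
This applies to $X_1\cup\dots\cup X_r$, which gives the first assertion.
It also applies to $(X_1\cup\dots\cup X_{r-1})\cap X_r$, so that
\[
\tilde H_{m-2}(X_1\cup\dots\cup X_{r-1})\oplus\tilde H_{m-2}(X_r)\to\tilde H_{m-2}(X_1\cup\dots\cup X_r)
\]
is surjective. The second assertion follows by induction on $r$.
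\end{proof}

\begin{remark}
This is a general position variant of the Solomon--Tits theorem.
Subcomplexes of buildings cut out by opposition conditions have been studied by Abramenko \cite{Abramenko} and, in connection with Phan's theorems, by Devillers, Gramlich and M\"uhlherr \cite{DGM}. The complex of the next section is of this kind.
\end{remark}

\section{The relative Steinberg module}

Let $F\subset L$ be a quadratic pair and let $n\geq 1$. We put $V=L^n$ and $G=\GL_n(L)$, and we regard $V$ as an $F$-vector space of dimension $2n$.
If $W\subset V$ is an $F$-subspace, $WL$ denotes its $L$-span.

\begin{definition}
A complete flag $W_1\subset\dots\subset W_{2n-1}$ of $F$-subspaces of $V$ is \emph{generic} if
\[
W_bL+W_{2n-b}=V\quad\text{for }1\leq b\leq n.
\]
Let $\Omega$ be the set of generic flags. The \emph{relative Steinberg module} is the $G$-module
\[
\St_n(L/F)=\tilde H_{2n-2}(T_\Omega;\Z).
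\]
\end{definition}

In terms of a basis spanning the flag, the $b$th condition says that a $k$-linear map $L^b\oplus F^{2n-b}\to V$ is surjective. Hence $\Omega$ is open.
It contains the \emph{standard flag}, given in terms of the standard basis $e_1,\dots,e_n$ of $V$ by
\begin{equation}\label{eqn:standard}
\begin{aligned}
W_b&=e_1F+\dots+e_bF,\\
W_{2n-b}&=e_1F+\dots+e_bF+e_{b+1}L+\dots+e_nL
\end{aligned}
\qquad(1\leq b\leq n).
\end{equation}

\begin{lemma}\label{lem:transitive}
The group $G$ acts transitively on $\Omega$.
\end{lemma}

\begin{proof}
Let $(W_i)$ be generic. The condition for $b=n$ and a dimension count show that $W_n\otimes_FL\to V$ is an isomorphism. Hence $V/W_n=W_n\otimes_F(L/F)$.
The bimodule $L/F$ has dimension one on both sides. Therefore $Y\mapsto W_n+YL$ is an isomorphism from the poset of $F$-subspaces of $W_n$ to the poset of $F$-subspaces of $V$ containing $W_n$.

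Write $W_{2n-b}=W_n+Y_bL$, so that $Y_1\supset\dots\supset Y_n=0$ and $\dim_FY_b=n-b$. The $b$th condition becomes $W_b+Y_b=W_n$.
Thus $(W_b)$ and $(Y_b)$ are opposite flags in $W_n$. So there is a basis $e_1,\dots,e_n$ of $W_n$ such that $W_b$ is spanned by its first $b$ members and $Y_b$ by the others.
This is an $L$-basis of $V$ in which the flag has the form \eqref{eqn:standard}.
\end{proof}

From now on $(W_i)$ is the standard flag. For $I\subset\{1,\dots,2n-1\}$, let $G_I\subset G$ be the stabilizer of the subspaces $W_i$ with $i\in I$.
For $1\leq a\leq n$, write matrices in blocks of sizes $a$ and $n-a$. Then:
\begin{itemize}
	\item $G_{\{a\}}$ consists of the block upper triangular matrices whose first diagonal block lies in $\GL_a(F)$.
	\item $G_{\{2n-a\}}$ consists of the block lower triangular matrices whose first diagonal block lies in $\GL_a(F)$.
\end{itemize}
For the second statement, note that $e_{a+1}L+\dots+e_nL$ is the largest $L$-subspace of $W_{2n-a}$.

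Let $\pi\colon\{1,\dots,2n-1\}\to\{1,\dots,n\}$ be the folding map $\pi(i)=\min(i,2n-i)$.
For $S=\{s_1<\dots<s_r\}\subset\{1,\dots,n\}$, the group $M_S=G_{\pi^{-1}(S)}$ is the block diagonal group
\begin{equation}\label{eqn:levi}
M_S=\GL_{s_1}(F)\times\GL_{s_2-s_1}(F)\times\dots\times\GL_{s_r-s_{r-1}}(F)\times\GL_{n-s_r}(L).
\end{equation}
In particular, $M_\varnothing=G$.

We use the following theorem of Nesterenko and Suslin \cite[\S1]{NS}. If $N$ is a vector space over the infinite field $k$ and $K$ is a prime field, then
\begin{equation}\label{eqn:NS}
H_p(k^\times;H_q(N;K))=0\quad\text{for all $p\geq 0$ and $q>0$,}
\end{equation}
where $k^\times$ acts on $N$ by scalars.

\begin{lemma}\label{lem:levi}
For every $I$, the inclusion $M_{\pi(I)}\subset G_I$ induces an isomorphism on integral homology.
\end{lemma}

\begin{proof}
We can pass from $I$ to $\pi^{-1}\pi(I)$ one element at a time. So it suffices to consider $G_{I'}\subset G_I$, where $I'=I\cup\{2n-i\}$ for some $i\in I$ with $i\neq n$.
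Let $a=\pi(i)$ and let $\epsilon$ be the projection of $V$ onto the first $a$ coordinates.

The group $G_I$ is the group of units of the $k$-algebra
\[
R=\{f\in\mathrm{End}_L(V)\mid f(W_j)\subset W_j\text{ for all }j\in I\}.
\]
By \eqref{eqn:standard}, $R$ contains $\epsilon$, so it is the direct sum of its four corners with respect to $\epsilon$.
One off-diagonal corner is zero, because $i\in I$. Let $N$ be the other one.
Then $G_I=G_{I'}\ltimes(1+N)$, and $1+N$ is isomorphic to the $k$-vector space $N$.
The elements $t\epsilon+(1-\epsilon)$ with $t\in k^\times$ form a central subgroup of $G_{I'}$, which acts on $N$ through $t$ or through $t^{-1}$.

By \eqref{eqn:NS} and the Hochschild--Serre spectral sequence of this central subgroup, $H_*(G_{I'};H_q(N;K))=0$ for $q>0$.
Hence $G_{I'}\to G_I$ is an isomorphism on homology with coefficients in every prime field, and therefore on integral homology.
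\end{proof}

\begin{lemma}\label{lem:bar}
The complex $B_n$ is the mapping cone of the map on chains induced by
\[
\hocolim_{\varnothing\neq S\subset\{1,\dots,n\}}BM_S\to BG.
\]
\end{lemma}

\begin{proof}
Compute $B$ by the normalized bar construction. Its rank $n$ part is the sum of the complexes
\[
C_*(\GL_{a_1}(F))\otimes\dots\otimes C_*(\GL_{a_r}(F))\otimes C_*(\GL_b(L))[r]
\]
over all decompositions $n=a_1+\dots+a_r+b$ with $r\geq 0$, $a_j\geq 1$ and $b\geq 0$. The bar differential multiplies two adjacent factors.
These decompositions correspond to the subsets $S=\{a_1,a_1+a_2,\dots,a_1+\dots+a_r\}$ of $\{1,\dots,n\}$, and multiplying two adjacent factors corresponds to removing an element of $S$.
By \eqref{eqn:levi}, the Eilenberg--Zilber maps give a quasi-isomorphism from $B_n$ to the total complex of the cube $S\mapsto C_*(M_S)$. This total complex is the stated mapping cone.
\end{proof}

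\begin{theorem}[The relative vanishing line]\label{thm:main}
For every $n\geq 1$, there is an isomorphism
\[
H_d(B_n)\simeq H_{d-2n+1}(\GL_n(L);\St_n(L/F)).
\]
\end{theorem}

\begin{proof}
The group $G$ preserves the types of the simplices of $T_\Omega$. By Lemma~\ref{lem:transitive}, the standard chamber is a strict fundamental domain.
Hence the homotopy orbit space $(T_\Omega)_{hG}$ is the homotopy colimit of the spaces $BG_I$ over the nonempty subsets $I$, ordered by reverse inclusion.
Consider the maps
\[
\hocolim_{I\neq\varnothing}BG_I\leftarrow\hocolim_{I\neq\varnothing}BM_{\pi(I)}\rightarrow\hocolim_{S\neq\varnothing}BM_S
\]
over $BG$. The first one is a homology isomorphism by Lemma~\ref{lem:levi}.
The second one is an equivalence by cofinality: for $S\neq\varnothing$, the poset of nonempty $I$ with $\pi(I)\subset S$ has the largest element $\pi^{-1}(S)$.

By Lemma~\ref{lem:bar}, $B_n$ is thus quasi-isomorphic to the cone of $C_*((T_\Omega)_{hG})\to C_*(BG)$. This cone is $C_*(G;\tilde C_*(T_\Omega))[1]$.
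By Proposition~\ref{prop:spherical} with $m=2n$, the complex $\tilde C_*(T_\Omega)$ is quasi-isomorphic to $\St_n(L/F)[2n-2]$.
\end{proof}

\begin{remark}
The mechanism is modelled on the proof of the vanishing line in \cite{GKRW}, where the range is doubled by using pairs of flags in one vector space.
Here we use a single flag in a vector space of twice the dimension, and its upper and lower halves play the roles of the two flags.
For $n=2$, the pairs $\mathbb R\subset\C$ and $\C\subset\HH$ were compared in degrees $\leq 3$, by means of hyperbolic geometry, in the work of Dupont, Parry and Sah \cite{DPS}.
\end{remark}

\section{Homological stability}

For a division ring $D$, let $\sigma\in A_D$ be the $0$-chain of $\GL_1(D)$ given by the base point. Let $\bar A_D$ be the cone of left multiplication by $\sigma$.
It is a right $A_D$-module, and its homology in rank $n$ is $H_*(\GL_n(D),\GL_{n-1}(D);\Z)$.
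For a quadratic pair, we have
\begin{equation}\label{eqn:base-change}
\bar A_L\simeq\bar A_F\otimes^{\mathrm L}_{A_F}A_L.
\end{equation}

\begin{lemma}\label{lem:filtration}
Let $N=\bigoplus_{m\geq 0}N_m$ be a right differential graded $A_F$-module, graded by rank.
The rank $n$ part of $N\otimes^{\mathrm L}_{A_F}A_L$ has a finite filtration with quotients $N_{n-j}\otimes^{\mathrm L}_\Z B_j$ for $0\leq j\leq n$.
\end{lemma}

\begin{proof}
Filter $N$ by the submodules $\bigoplus_{m\geq p}N_m$. The algebra $A_F$ acts on the quotients through its augmentation.
\end{proof}

\begin{remark}[The lemma of Bass and Tate]\label{rmk:BT}
Let $L$ be commutative. By \cite{NS}, the homology of $\bar A_F$ in rank $m$ vanishes in degrees $<m$ and is $K^M_m(F)$ in degree $m$, and similarly for $L$.
By Lemma~\ref{lem:filtration} and Theorem~\ref{thm:main}, only the terms $j\leq r+1$ contribute to $H_{n+r}(\GL_n(L),\GL_{n-1}(L))$.
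For $r=0$, this says that $K^M_n(L)$ is generated by $K_n^M(F)$ and $K^M_{n-1}(F)\otimes L^\times$.
Since this last statement fails for suitable biquadratic extensions \cite{Becher}, so does the vanishing line.
\end{remark}

\begin{proposition}[Ascent of stability]\label{prop:ascent}
Let $F\subset L$ be a quadratic pair, let $K$ be a field with $H_1(L^\times;K)=0$, and let $3/2\leq\lambda\leq 2$. Suppose that
\[
H_d(\GL_m(F),\GL_{m-1}(F);K)=0\quad\text{for all $m$ and all }d<\lambda m.
\]
Then
\[
H_d(\GL_n(L),\GL_{n-1}(L);K)=0\quad\text{for all $n$ and all }d<\lambda n-(2\lambda-3).
\]
\end{proposition}

\begin{proof}
By \eqref{eqn:base-change}, Lemma~\ref{lem:filtration} and the K\"unneth formula, it suffices to show that $H_d(B_j\otimes K)=0$ for $d<\lambda j-(2\lambda-3)$.

For $j=0$, this holds because $2\lambda-3\geq 0$.
For $j=1$, the complex $B_1$ is the cone of $C_*(F^\times)\to C_*(L^\times)$. By the assumption on $L^\times$, the homology of $B_1\otimes K$ vanishes in degrees $<2$, and $2\geq 3-\lambda$.
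For $j\geq 2$, we apply Theorem~\ref{thm:main} and note that
\[
(2j-1)-\bigl(\lambda j-(2\lambda-3)\bigr)=(2-\lambda)(j-2)\geq 0.\qedhere
\]
\end{proof}

We now specialize to $\C\subset\HH$, and we need two known results:
\begin{itemize}
	\item For every prime $\ell$, we have $H_d(\GL_m(\C),\GL_{m-1}(\C);\F_\ell)=0$ for $d<5m/3$ \cite[Theorem F(iii)]{GKRW}.
	\item For every prime $\ell$, the map from the classifying space of the discrete group $\GL_\infty(\HH)$ to that of the topological group $\GL_\infty(\HH)$ is an isomorphism on $\F_\ell$-homology \cite[\S4]{Suslin} (see also \cite[\S VI.3]{Weibel}).
\end{itemize}

\begin{theorem}[Milnor's conjecture for the quaternions]\label{thm:quaternions}
Let $\ell$ be a prime.
\begin{enumerate}
	\item $H_d(\GL_n(\HH),\GL_{n-1}(\HH);\F_\ell)=0$ for $d<(5n-1)/3$.
	\item For the Lie groups $G=\GL_n(\HH)$ and $G=\SL_n(\HH)$, the map $H_d(BG^\delta;\F_\ell)\to H_d(BG;\F_\ell)$ is an isomorphism for $d\leq 5n/3$.
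\end{enumerate}
\end{theorem}

\begin{proof}
(i) The abelianization of $\HH^\times$ is $\mathbb R_{>0}$, which is divisible. So Proposition~\ref{prop:ascent} applies with $K=\F_\ell$ and $\lambda=5/3$.

(ii) If $d\leq 5n/3$ and $m>n$, then $d+1<(5m-1)/3$. By (i), the map $\GL_n(\HH)\to\GL_\infty(\HH)$ of discrete groups is therefore an isomorphism on $H_d(-;\F_\ell)$.
The same holds for the classifying spaces of the topological groups, since $B\mathrm{Sp}(n)\to B\mathrm{Sp}$ is $(4n+3)$-connected.
The claim for $\GL_n(\HH)$ now follows from Suslin's theorem.
Finally, $\GL_n(\HH)=\SL_n(\HH)\times\mathbb R_{>0}$, and the second factor is $\F_\ell$-acyclic both as a discrete group and as a Lie group.
\end{proof}

\begin{remark}
The constant $5/3$ enters only through the input for $\C$. Any improvement of it up to $2$ passes to $\HH$ by Proposition~\ref{prop:ascent}.
\end{remark}

\section{The Goncharov Lie coalgebra}

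In this section, $L/F$ is a quadratic extension of infinite fields and all complexes have rational coefficients.
The algebra $A_F$ is then an $E_\infty$-algebra, and we may work with commutative differential graded algebras.
Its $E_\infty$-homology $H^{E_\infty}_{n,d}(A_F)$ is the space of generators of rank $n$ and degree $d$ in a minimal model.
By \cite[Theorems A and B]{GKRW}, this space vanishes for $d\leq 2n-2$, except for the line $\Q\sigma$ in bidegree $(1,0)$.
The \emph{Goncharov Lie coalgebra} \cite{KRS1} is
\[
\G(F)=\bigoplus_{n\geq 1}\G_n(F),\qquad \G_n(F)=H^{E_\infty}_{n,2n-1}(A_F).
\]
Its cobracket is the component of the differential of a minimal model that lies in $\Lambda^2\G(F)$. The rank $n$ is now called the \emph{weight}.

For a positively graded Lie coalgebra $\mathcal L$, we write $\CE(\mathcal L)=\Lambda^*\mathcal L$ for its Chevalley--Eilenberg complex and $H^*(\mathcal L)$ for its cohomology.
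Recall that $\mathcal L$ is cofree if and only if $H^2(\mathcal L)=0$. In this case $H^i(\mathcal L)=0$ for all $i\geq 2$, and $H^1(\mathcal L)$ is the space of cogenerators.

Let $\G'\subset\G(L)$ be the image of $\G(F)$. It is a Lie subcoalgebra, so
\[
\I=\G(L)/\G'
\]
is a Lie coalgebra.

\begin{theorem}[Relative freeness]\label{thm:cofree}
The Lie coalgebra $\I$ is cofree, and for every $n\geq 1$ there is a natural surjection
\[
H_0(\GL_n(L);\St_n(L/F)\otimes\Q)\to H^1(\I)_n.
\]
\end{theorem}

\begin{proof}
The complex $B$ is the pushout of $\Q\leftarrow A_F\to A_L$ in $E_\infty$-algebras. So there is a long exact sequence
\[
\dots\to H^{E_\infty}_{n,d}(A_F)\to H^{E_\infty}_{n,d}(A_L)\to H^{E_\infty}_{n,d}(B)\to H^{E_\infty}_{n,d-1}(A_F)\to\cdots.
\]
The first map is the identity on $\Q\sigma$. Hence $H^{E_\infty}_{n,d}(B)$ is zero for $d<2n-1$ and is $\I_n$ for $d=2n-1$.

Let $(\Sym X,\partial)$ be a minimal model of $B$. We regrade it cohomologically, giving an element of rank $n$ and homological degree $d$ the degree $2n-d$. This does not change any signs.
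Then $X=X^1\oplus X^{\leq 0}$ with $X^1=\I$, and Theorem~\ref{thm:main} says that
\begin{equation}\label{eqn:B-vanishing}
H^i(\Sym X)=0\quad\text{for }i\geq 2.
\end{equation}

Let $J$ be the ideal generated by $X^{\leq 0}$. If $x\in X^{\leq 0}$, then $\partial x$ is decomposable of degree $\leq 1$, so each of its monomials has a factor in $X^{\leq 0}$. Thus $J$ is stable under $\partial$.
By naturality of the cobracket for $A_L\to B$, the quotient by $J$ is $\CE(\I)$. We obtain an exact sequence of complexes
\begin{equation}\label{eqn:ideal}
0\to J\to\Sym X\to\CE(\I)\to 0.
\end{equation}

We prove by induction on the weight $n$ that $H^i(\I)_n=0$ for $i\geq 2$. Assume that this holds in all weights $<n$. We claim that
\begin{equation}\label{eqn:J-vanishing}
H^i(J)_n=0\quad\text{for }i\geq 2.
\end{equation}
To a monomial in $J$, attach three integers:
\begin{itemize}
	\item $q$ is its number of factors minus its degree.
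	\item $m$ is the total weight of its factors in $X^{\leq 0}$.
	\item $\rho$ is the number of its factors in $X^{\leq 0}$.
\end{itemize}
In a fixed weight and degree, these integers take finitely many values, and $m\geq 1$.
The quadratic part of $\partial$ preserves $q$, and the higher parts increase it. The quadratic part replaces one generator by two, in one of three ways:
\begin{enumerate}
	\item A generator in $X^1$ is replaced by two generators in $X^1$. This preserves $m$ and $\rho$.
	\item A generator in $X^{\leq 0}$ is replaced by one in $X^1$ and one in $X^{\leq 0}$. This decreases $m$.
	\item A generator in $X^{\leq 0}$ is replaced by two generators in $X^{\leq 0}$. This preserves $m$ and increases $\rho$.
\end{enumerate}
Filter the weight $n$ part of $J$ lexicographically by $(q,-m,\rho)$. Only the terms of type (i) survive in the associated graded complex.
That complex is therefore a direct sum of complexes $\CE(\I)_{n-m}\otimes Y$, where $m\geq 1$ and $Y$ is a graded vector space concentrated in degrees $\leq 0$.
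By the induction hypothesis, these have no cohomology in degrees $\geq 2$. This proves \eqref{eqn:J-vanishing}.

By \eqref{eqn:ideal} and \eqref{eqn:J-vanishing}, the map $H^i(\Sym X)_n\to H^i(\I)_n$ is surjective for every $i\geq 1$.
For $i\geq 2$, its source is zero by \eqref{eqn:B-vanishing}, which completes the induction.
For $i=1$, its source is $H_{2n-1}(B_n)$, which is the stated group of coinvariants by Theorem~\ref{thm:main}.
\end{proof}

Put $M=H^1(\I)$. It is a comodule over $\G'$.

\begin{corollary}[The Gysin sequence]\label{cor:gysin}
There is a long exact sequence
\[
\dots\to H^i(\G')\to H^i(\G(L))\to H^{i-1}(\G';M)\to H^{i+1}(\G')\to\cdots.
\]
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:cofree}, the Hochschild--Serre spectral sequence $H^p(\G';H^q(\I))\Rightarrow H^{p+q}(\G(L))$ is concentrated in the rows $q=0$ and $q=1$.
\end{proof}

\begin{corollary}[A criterion for descent]\label{cor:descent}
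Suppose that $L/F$ is separable, with Galois group $\Gamma$. The following conditions are equivalent:
\begin{enumerate}
	\item The map $H^*(\G')\to H^*(\G(L))^\Gamma$ is an isomorphism.
	\item $M^\Gamma=0$.
\end{enumerate}
They hold if $H_0(\GL_n(L)\rtimes\Gamma;\St_n(L/F)\otimes\Q)=0$ for all $n\geq 1$.
\end{corollary}

\begin{proof}
The group $\Gamma$ acts trivially on $\G'$. Taking invariants in Corollary~\ref{cor:gysin} shows that (i) is equivalent to the vanishing of $H^*(\G';M^\Gamma)$.
If $M^\Gamma\neq 0$, its part of lowest weight lies in $H^0(\G';M^\Gamma)$. So (i) and (ii) are equivalent.

The action of $\Gamma$ on $L^n$ is $F$-linear, preserves $\Omega$, and fixes the standard flag. Hence the isomorphism of Theorem~\ref{thm:main} and the surjection of Theorem~\ref{thm:cofree} are $\Gamma$-equivariant. This gives the last statement.
\end{proof}

For $n=1$, the coinvariants of $\St_1(L/F)$ under $L^\times$ are $L^\times/F^\times$, on which the generator of $\Gamma$ acts by $-1$. We do not know whether the condition of Corollary~\ref{cor:descent} holds for all $n$.
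Full Galois descent would require in addition that $\G(F)\to\G(L)$ be injective.

\begin{remark}[Sharpness]\label{rmk:sharp}
Let $F=\Q$ and $L=\Q(i)$. By \cite[Theorem A]{KRS2}, $\G(F)$ and $\G(L)$ are the Lie coalgebras of mixed Tate motives, so they are cofree.
The quotient $\G'$ of $\G(F)$ is then cofree by the Shirshov--Witt theorem.
Corollary~\ref{cor:gysin} gives $H^1(\G';M)=0$, so that $M$ is a cofree comodule over $\G'$.
Both $M_1=(L^\times/F^\times)\otimes\Q$ and $\G'_1=F^\times\otimes\Q$ are nonzero, and hence $M_n\neq 0$ for every $n\geq 1$.
By Theorems \ref{thm:cofree} and~\ref{thm:main}, $H_{2n-1}(B_n)\neq 0$ for every $n\geq 1$.
\end{remark}

\end{document}
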